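\documentclass[11pt, a4paper]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumerate, hyperref}

\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A local limit theorem for percolation clusters]{A local limit theorem for critical percolation~clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For critical bond percolation in high dimensions, the probability that the cluster of the origin has exactly $n$ vertices is shown to be of order $n^{-3/2}$. This holds for the nearest-neighbour model when $d\ge11$ and for sufficiently spread-out models when $d>6$. The proof rests on a Tauberian argument for vector-valued sequences which requires smoothness of a boundary function but no analytic continuation. As an application, the asymptotic formulae predicted by Hara and Slade for the cluster-size distribution and for the two-point function at fixed cluster size are established for sufficiently spread-out models in every dimension $d>6$.
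\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Much of the theory of high-dimensional percolation is built on the following result of Aizenman and Newman \cite{AN84} and Barsky and Aizenman \cite{BA91}; see also \cite{HH17} and \cite{Hu22}.

\begin{thm}\label{MF}
Let $d>6$ and suppose that bond percolation on $\ZZ^d$ satisfies
\begin{equation}\label{H}
\tau(x)\lesssim(1+|x|)^{2-d},\quad x\in\ZZ^d.
\end{equation}
Then $\chi(p)\asymp(p_c-p)^{-1}$ for $0\le p<p_c$, and $\PP(|K|\ge n)\asymp n^{-1/2}$ for $n\ge1$.
\end{thm}

Here the edges are either the pairs of nearest neighbours in $\ZZ^d$ or, in the \emph{spread-out} model with range $L$, the pairs $\{x,y\}$ with $0<\|x-y\|_\infty\le L$. Under $\PP_p$ they are open independently with probability $p$. The open cluster of the origin is denoted by $K$, its expected number of vertices by $\chi(p)$ and the critical probability by $p_c$. Furthermore, $\PP=\PP_{p_c}$ and $\tau(x)=\PP(x\in K)$. The notation $a\lesssim b$ means that $a\le Cb$ for some constant $C$, and $a\asymp b$ means that $a\lesssim b\lesssim a$. The original hypothesis of Theorem~\ref{MF} is the triangle condition, which follows from \eqref{H}. Condition \eqref{H} is known for the nearest-neighbour model when $d\ge11$ (see \cite{FH17} and \cite{Ha08}) and for the spread-out model when $d>6$ and $L$ is sufficiently large (see \cite{HHS03}).

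The critical exponent of the cluster size is traditionally defined not by the tail but by the individual probabilities $P_n=\PP(|K|=n)$, which are expected to be of order $n^{-3/2}$; see \cite[Chapters~9 and~10]{Gr99}. Since $(P_n)$ is not known to be monotone, Theorem~\ref{MF} gives this only on average. The problem was studied by Hara and Slade, together with the corresponding one for
$$\tau_n(x)=\PP(x\in K,\ |K|=n),\qquad \widehat\tau_n(u)=\sum_{x\in\ZZ^d}\tau_n(x)\e^{\ii u\cdot x}.$$
For sufficiently spread-out models with $d>6$, and for the nearest-neighbour model with $d$ sufficiently large, it is shown in \cite[Theorem~1.1]{HS00a} that there are constants $A,B>0$ such that
\begin{equation}\label{HS}
\sum_{n\ge1}\widehat\tau_n(u)\e^{-nt}=\frac{A+o(1)}{B^2|u|^2+2^{3/2}t^{1/2}}
\end{equation}
as $t\to0+$ and $u\to0$ jointly. Formal inversion of \eqref{HS} predicts that $P_n\sim A(8\pi)^{-1/2}n^{-3/2}$ and that $\tau_n$, suitably rescaled, converges to the two-point function of integrated super-Brownian excursion. However, \eqref{HS} concerns only real values of $t$. In \cite{HS00b} the predictions were proved for the nearest-neighbour model in dimensions far above six, by carrying out the lace expansion for complex values of the parameter. For dimensions down to the critical one they were left open. To the author's knowledge, even the bound $P_n\lesssim n^{-3/2}$ has not been available in that range.

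The principal result below, Theorem~\ref{local}, states that \eqref{H} alone implies $P_n\asymp n^{-3/2}$, and it gives bounds for all the successive differences of the sequences $(P_n)$ and $(\tau_n)$. In Theorem~\ref{ISE} this is combined with \eqref{HS} to prove both predictions for sufficiently spread-out models in every dimension $d>6$.

The approach is taken from Seifert's Tauberian theorem for vector-valued sequences \cite{Se15}, which in turn adapts a technique of \cite{BCT16} and \cite{CS16}. The sequence is split by a cut-off near the singular frequency, and the remaining part is estimated by integrating by parts. Only finitely many derivatives of the generating function on its circle of convergence are needed, rather than a continuation beyond that circle as in \cite{FO90}. Most of the work lies in bounding these derivatives, which is done in Theorem~\ref{smooth} without any further use of the lace expansion. Instead the edges are exposed in two rounds, so that $|K|$ becomes, conditionally, a sum of independent random variables. This way of proving local limit theorems is familiar from the theory of random graphs, where the fluctuations are Gaussian; see \cite{BCK14}, and also \cite{PP11}. In the critical setting one has to produce summands of every order of magnitude, and these are found here by means of a capacity estimate.

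\section{Main results}\label{main}

\subsection{Preliminaries}\label{prelim}

It is assumed throughout that $d>6$ and that \eqref{H} holds. Let $\Omega$ denote the degree of the underlying graph. The positive constants $c$ and $C$ may change from line to line. They, and all implicit constants, may depend on the model and on the integers called $j$ and $k$. By Theorem~\ref{MF} all critical clusters are almost surely finite, and
\begin{equation}\label{tail}
\begin{gathered}
\PP(|K|\ge s)\lesssim s^{-1/2},\qquad \EE\min\{|K|,s\}\lesssim s^{1/2},\\
\EE\big[|K|^{j+1}\e^{-t|K|}\big]\lesssim t^{-j-1/2},\qquad M(h):=\EE\big[1-\e^{-h|K|}\big]\asymp h^{1/2}
\end{gathered}
\end{equation}
for $s,t>0$, $j\ge0$ and $0<h\le1$.

For a finite set $S\subset\ZZ^d$, let $\partial S$ be the set of edges $e$ with one endpoint $e^-$ in $S$ and the other endpoint $e^+$ outside $S$. A path or cluster \emph{off} $S$ is one formed using only edges with both endpoints outside $S$. The size of the cluster of a given vertex off $S$ is stochastically dominated by $|K|$.

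Two standard inequalities will be used; see \cite{Gr99}. The \emph{BK inequality} says that the probability of several increasing events occurring with pairwise disjoint finite witnesses is at most the product of their probabilities. The \emph{tree-graph inequality} of \cite{AN84} bounds $\PP_p(x_1,\dots,x_k\in K)$ by a sum over the binary trees with leaves at $0,x_1,\dots,x_k$ and over the positions in $\ZZ^d$ of their $k-1$ internal vertices. The summand is the product, over the edges of the tree, of the probability that the two ends are connected. In particular, $\EE_p|K|^2\le\chi(p)^3$.

Let $g(x)\asymp(1+|x|)^{2-d}$ be the Green function of simple random walk on $\ZZ^d$, and define the \emph{energy} of a finite set $S\ne\emptyset$ by
$$\cE(S)=\sum_{x,y\in S}g(x-y),$$
so that $\cE(S)\ge|S|$. The equilibrium measure $\nu$ of $S$ is supported on $S$ and satisfies $g*\nu\le1$ on $\ZZ^d$, with equality on $S$; see \cite[Section~6.5]{LL10}. Since $g$ is positive definite, the Cauchy--Schwarz inequality gives
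\begin{equation}\label{cap}
\nu(S)\ge |S|^2/\cE(S).
\end{equation}

The two-round exposure is as follows. Given a sufficiently small $\delta>0$, put $N=\delta^{-2}$ and define $p_0$ by $1-p_c=(1-p_0)(1-\delta)$. Then $\chi(p_0)\asymp\delta^{-1}$. Realise the critical configuration as $\omega=\omega_0\cup\omega_1$, where $\omega_0$ and $\omega_1$ are independent percolation configurations with parameters $p_0$ and $\delta$. Let $K_0$ be the cluster of the origin in $\omega_0$. Conditionally on $K_0=S$, the configuration $\omega$ off $S$ is critical percolation, and independently of it each edge of $\partial S$ is open with probability $\delta$.

For $e\in\partial K_0$ let $D_e$ be the $\omega$-cluster of $e^+$ off $K_0$, and let $\cD$ be the collection of distinct sets arising in this way. For $D\in\cD$ put
$$b(D)=\#\{e\in\partial K_0:D_e=D\},\qquad q_D=1-(1-\delta)^{b(D)}.$$
Let $\xi_D=1$ if $D\subset K$ and $\xi_D=0$ otherwise. Let $\cF$ be the $\sigma$-algebra generated by $K_0$ and by the restrictions of $\omega_0$ and $\omega_1$ to the edges off $K_0$. Then
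\begin{equation}\label{sum}
|K|=|K_0|+\sum_{D\in\cD}\xi_D|D|,
\end{equation}
and given $\cF$ the $\xi_D$ are independent Bernoulli variables with means $q_D$.

\begin{lem}\label{blob}
There exists $c_0\in(0,1)$ such that the following hold for all sufficiently small $\delta$ and all $k\ge1$. Call an $\omega_0$-cluster \emph{large} if it has at least $c_0N$ vertices, and let $\cN$ be the event that $K$ contains no large $\omega_0$-cluster.
\begin{enumerate}[(a)]
\item $\PP(|K_0|\ge c_0N)\asymp\delta$.
\item $\PP(\cE(K_0)>\Lambda N)\lesssim\Lambda^{-k}\delta$ for all $\Lambda\ge1$.
\item $\EE\big[|K|^k;\cN\big]\lesssim N^k\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
The upper bound in (a) follows from \eqref{tail}. If $c_0$ is small enough, then \eqref{tail} also gives $\EE[|K_0|;|K_0|<c_0N]\le\chi(p_0)/2$. Since $\EE|K_0|^2\le\chi(p_0)^3$, the Cauchy--Schwarz inequality yields $\PP(|K_0|\ge c_0N)\ge1/(4\chi(p_0))\gtrsim\delta$.

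For (b), expand $\cE(K_0)^k$ as a sum over $k$ pairs $(x_i,y_i)$ and apply the tree-graph inequality. Each of these $2k$ points is a leaf. Summing over one pair with the weight $g(x_i-y_i)$ removes two leaves and produces a factor of at most $\|\tau*g*\tau\|_\infty$, which is finite because $d>6$. What remains is a tree rooted at the origin with $2k-1$ edges. Hence $\EE\,\cE(K_0)^k\lesssim\chi(p_0)^{2k-1}\lesssim N^k\delta$, and (b) follows from Markov's inequality.

For (c), reveal the $\omega_0$-clusters contained in $K$ one at a time, using a queue which initially contains only the origin. At each step remove a vertex from the queue. If it has not yet been reached, reveal its $\omega_0$-cluster, reveal $\omega_1$ on the edges joining this cluster to unreached vertices, and add the far endpoint of each open edge to the queue. Let $Y$ be the number of vertices reached in this step. Given the past, $Y$ is stochastically dominated by $|K|$, and at most $\Omega Y$ edges are tested. Let $Z_i$ be the number of reached vertices and $Q_i$ the length of the queue after $i$ steps. Consider the process $\e^{Z_i/N}(1+\delta)^{Q_i}$, set equal to zero once a large cluster has appeared and stopped when the queue is empty. In one step it is multiplied by a factor whose conditional mean is at most
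$$\frac1{1+\delta}\,\EE\exp\Big(\frac{1+\Omega}{N}\min\{|K|,c_0N\}\Big)\le\frac{1+Cc_0^{1/2}\delta}{1+\delta},$$
provided that $(1+\Omega)c_0\le1$. For small $c_0$ the process is therefore a supermartingale, and Fatou's lemma gives $\EE[\e^{|K|/N};\cN]\le1+\delta$. Since $\PP(\cN^c)\le\PP(|K|\ge c_0N)\lesssim\delta$, it follows that $\EE[\e^{|K|/N}-1;\cN]\lesssim\delta$. This implies (c).
\end{proof}

\subsection{A Tauberian theorem for differences}

The next result is a variant of \cite[Theorem~2.1(a)]{Se15} for generating functions with a singularity of power type, and it is proved by the same method. Write $\Delta x_n=x_{n+1}-x_n$.

\begin{thm}\label{Taub}
Let $(x_n)_{n\ge0}$ be a sequence in a complex Banach space such that $G(\zeta)=\sum_{n\ge0}x_n\e^{-n\zeta}$ converges for $\operatorname{Re}\zeta>0$. Let $k\ge0$ and $\alpha\in(0,1)$, and suppose that
$$\|G^{(j)}(t+\ii\theta)\|\lesssim|\theta|^{-\alpha-j},\quad 0<t\le1,\ 0<|\theta|\le\pi,\ 0\le j\le k+1.$$
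Then $\|\Delta^kx_n\|\lesssim n^{\alpha-1-k}$ for $n\ge1$.
\end{thm}

\begin{proof}
Fix $t\in(0,1]$, and put $y_n=\e^{-nt}x_n$ and $H(\theta)=(\e^{\ii\theta}-1)^kG(t+\ii\theta)$. Then $H$ is smooth and $2\pi$-periodic, $\|H^{(j)}(\theta)\|\lesssim|\theta|^{k-\alpha-j}$ for $j\le k+1$, and
$$\Delta^ky_n=\frac1{2\pi}\int_{-\pi}^\pi\e^{\ii n\theta}H(\theta)\,\dd\theta.$$
Take a smooth function $\psi:\RR\to[0,1]$ which vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$, and put $\psi_\varepsilon(\theta)=\psi(\theta/\varepsilon)$ for $0<\varepsilon\le1$. The contribution of $(1-\psi_\varepsilon)H$ to the integral is $O(\varepsilon^{k+1-\alpha})$. The derivative of order $k+1$ of $\psi_\varepsilon H$ vanishes for $|\theta|\le\varepsilon$ and is $O(|\theta|^{-1-\alpha})$ elsewhere. Thus $k+1$ integrations by parts give
$$\|\Delta^ky_n\|\lesssim\varepsilon^{k+1-\alpha}+n^{-k-1}\varepsilon^{-\alpha},$$
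uniformly in $t$. Now take $\varepsilon=1/n$ and let $t\to0+$.
\end{proof}

\subsection{Smoothness of the generating function}

Theorem~\ref{Taub} will be applied in the space $\ell^1(\ZZ^d)$ to the function
$$G(\zeta)=\sum_{n\ge1}\tau_n\e^{-n\zeta},\quad\operatorname{Re}\zeta>0.$$

\begin{thm}\label{smooth}
For each $j\ge0$,
$$\|G^{(j)}(t+\ii\theta)\|_1\lesssim|t+\ii\theta|^{-1/2-j},\quad 0<t\le\pi,\ |\theta|\le\pi.$$
\end{thm}

\begin{rem}
It follows that $G$ has a boundary function on the imaginary axis which is infinitely differentiable away from $2\pi\ii\ZZ$. No claim is made about analytic continuation across the axis.
\end{rem}

Cancellation at frequency $\theta$ will come from those terms in \eqref{sum} for which $|D|$ is not much smaller than $1/|\theta|$ but at most $\pi/|\theta|$. The following lemma shows that there are many such terms. For $1\le m\le N$, put
\begin{equation}\label{window}
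\Lambda=\Lambda(m)=(N/m)^{1/100},\qquad\cD_m=\{D\in\cD:\Lambda^{-22}m\le|D|\le m\},
\end{equation}
and let $V_m=\sum_{D\in\cD_m}q_D(1-q_D)$.

\begin{lem}\label{key}
Let $1\le m\le N$, and let $S$ be a possible value of $K_0$ such that $|S|\ge c_0N$ and $\cE(S)\le\Lambda N$. Then
$$\PP\big(V_m<\Lambda^{45}\,\big|\,K_0=S\big)\lesssim\e^{-c\Lambda}.$$
\end{lem}

\begin{proof}
It may be assumed that $\Lambda$ is larger than any given constant. The hypotheses and \eqref{cap} give
\begin{equation}\label{S}
|S|\le\Lambda N,\qquad|\partial S|\lesssim\Lambda N,\qquad\nu(S)\gtrsim N/\Lambda,
\end{equation}
where $\nu$ is the equilibrium measure of $S$. Since $V_m$ depends only on $\omega$ off $S$, all probabilities in this proof refer to ordinary critical percolation.

\emph{Step 1: escaping from $S$.} Let $U\supset S$ be a finite set and, for $e\in\partial U$, let $C_e$ be the cluster of $e^+$ off $U$. The first claim is that there is a constant $c_1\in(0,1)$ such that, whenever $|U\setminus S|\le c_1N/\Lambda$,
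\begin{equation}\label{escape}
\sum_{e\in\partial S\cap\partial U}\PP(|C_e|\ge s)\gtrsim N\Lambda^{-3}s^{-1/2},\quad s\ge1.
\end{equation}

Let $0<h\le1$, and mark the vertices independently with probability $1-\e^{-h}$. A given vertex $x\in S$ is joined to a marked vertex with probability $M(h)$. On this event take a simple open path from $x$ to a marked vertex, and let $v$ be its last vertex in $U$. Either $v$ is marked, or there is an edge $e\in\partial U$ with $e^-=v$ such that $e^+$ is joined off $U$ to a marked vertex. The latter event has probability $u_e=\EE[1-\e^{-h|C_e|}]$, so the BK inequality gives
$$M(h)\le\sum_{v\in U}\tau(x-v)\Big(h+\sum_{e\in\partial U,\,e^-=v}u_e\Big).$$
Integrating with respect to $\nu$ and using $\tau*\nu\lesssim g*\nu\le1$ yields
$$\nu(S)M(h)\lesssim h|U|+\sum_{e\in\partial U}u_e.$$
At most $\Omega|U\setminus S|$ edges of $\partial U$ lie outside $\partial S$, and for each of these $u_e\le M(h)$. By \eqref{S} their contribution can be absorbed into the left-hand side if $c_1$ is small. For the other edges \eqref{tail} gives $u_e\le Chs^{1/2}+\PP(|C_e|\ge s)$. Hence the sum in \eqref{escape} is at least
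$$cN\Lambda^{-1}h^{1/2}-C\Lambda Nhs^{1/2}.$$
The claim follows on taking $h^{1/2}$ to be a small multiple of $\Lambda^{-2}s^{-1/2}$. In particular, the case $U=S$, $s=1$ shows that
\begin{equation}\label{bdry}
|\partial S|\gtrsim N\Lambda^{-3}.
\end{equation}

\emph{Step 2: the case $m<\Lambda^{22}$.} In this case $\cD_m$ contains all the singletons in $\cD$, and for each of them $q_D(1-q_D)\gtrsim\delta$. By \eqref{bdry} there are at least $cN\Lambda^{-3}$ pairwise non-adjacent vertices of the form $e^+$ with $e\in\partial S$. These are isolated off $S$ independently, each with probability at least $(1-p_c)^\Omega$. Since $N\ge\Lambda^{100}$, a Chernoff bound shows that
$$V_m\gtrsim\delta N\Lambda^{-3}\ge\Lambda^{47}$$
outside an event of probability $O(\e^{-c\Lambda})$. This settles the present case, so from now on let $s=\Lambda^{-22}m\ge1$.

\emph{Step 3: clusters with at least $s$ vertices.} Let $X_1$ be the number of edges $e\in\partial S$ with $|D_e|\ge s$. Choose $J=\lceil\Lambda^5s^{1/2}\rceil$ edges $e_1,\dots,e_J$ of $\partial S$ independently and uniformly, and let $E$ be the event that $|D_{e_i}|<s$ for all $i$. Reveal these clusters in turn, and put $U_i=S\cup D_{e_1}\cup\dots\cup D_{e_i}$.

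After $i$ steps the edges off $U_i$ are unexamined, and for $e\in\partial S\cap\partial U_i$ the set $D_e$ is the cluster of $e^+$ off $U_i$. As long as $|U_i\setminus S|\le c_1N/\Lambda$, it follows from \eqref{S} and \eqref{escape} that the conditional probability of $|D_{e_{i+1}}|\ge s$ is at least $c\Lambda^{-4}s^{-1/2}$. Moreover, $|U_{i+1}\setminus U_i|$ is conditionally dominated by $|K|$, and
$$\EE\exp\big(\min\{|K|,s\}/s\big)\le1+Cs^{-1/2}$$
by \eqref{tail}. On $E$ all these increments are less than $s$. Distinguishing whether or not $|U_J\setminus S|\le c_1N/\Lambda$, and noting that $N/s=\Lambda^{122}$, one obtains
$$\PP(E)\le\big(1-c\Lambda^{-4}s^{-1/2}\big)^J+\exp\Big(CJs^{-1/2}-\frac{c_1N}{\Lambda s}\Big)\lesssim\e^{-c\Lambda}.$$
On the other hand, $\PP(E\,|\,\omega)\ge1/2$ whenever $X_1\le|\partial S|/(2J)$. In view of \eqref{bdry},
\begin{equation}\label{X1}
X_1>\frac{|\partial S|}{2J}\gtrsim\Lambda^3Nm^{-1/2}
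\end{equation}
outside an event of probability $O(\e^{-c\Lambda})$.

\emph{Step 4: clusters with too many contacts.} Put $\beta=1/\delta=N^{1/2}$, and let $X_2$ be the number of edges $e\in\partial S$ with $b(D_e)\ge\beta$. The argument in this step follows an idea of \cite{Hu21}. Define the weight of a set of vertices outside $S$ to be the number of edges of $\partial S$ which end in it. Let $Z$ be the largest number of vertex-disjoint connected open subgraphs off $S$ each having weight at least $\beta$.

Take a rooted spanning tree of a set $D\in\cD$ with $b(D)\ge\beta$. Repeatedly remove a vertex together with all its descendants, choosing each time a minimal such subtree of weight at least $\beta$. Each piece removed has weight at most $\Omega+\Omega\beta\le2\Omega\beta$, and what is left at the end has weight less than $\beta$. So there are at least $b(D)/(4\Omega\beta)$ pieces, and consequently $X_2\le4\Omega\beta Z$.

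If $Z\ge\ell$, then there are at least $\ell!\,\beta^{2\ell}$ sequences $(e_1,f_1,\dots,e_\ell,f_\ell)$ in $\partial S$ for which the connections between $e_i^+$ and $f_i^+$, $1\le i\le\ell$, occur disjointly. By \eqref{H},
$$\sum_{e,f\in\partial S}\tau(e^+-f^+)\lesssim\cE(S)\le\Lambda\beta^2,$$
so the BK inequality gives $\PP(Z\ge\ell)\le(C\Lambda)^\ell/\ell!$. Taking $\ell=\lceil\Lambda^2\rceil$ shows that
\begin{equation}\label{X2}
X_2\lesssim\Lambda^2\beta\le\Lambda^2Nm^{-1/2}
\end{equation}
outside an event of probability $O(\e^{-\Lambda})$.

\emph{Step 5: clusters with more than $m$ vertices.} Let $X_3$ be the number of edges $e\in\partial S$ with $|D_e|>m$ and $b(D_e)<\beta$. Put $a=\Lambda^2Nm^{-1/2}$ and $\ell=\lfloor\Lambda\rfloor$, so that $\ell\beta\le a$. If $X_3\ge2a$, then there are at least $a^\ell$ sequences of $\ell$ edges in $\partial S$ which end in distinct clusters of size greater than $m$. By the BK inequality, \eqref{tail} and \eqref{S}, the expected number of such sequences is at most $(C\Lambda Nm^{-1/2})^\ell$. Hence
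\begin{equation}\label{X3}
\PP\big(X_3\ge2\Lambda^2Nm^{-1/2}\big)\le(C/\Lambda)^\ell\lesssim\e^{-\Lambda}.
\end{equation}

At least $X_1-X_2-X_3$ edges $e\in\partial S$ satisfy both $D_e\in\cD_m$ and $b(D_e)<\beta$. By \eqref{X1}, \eqref{X2} and \eqref{X3}, this number is at least $Nm^{-1/2}$ outside an event of probability $O(\e^{-c\Lambda})$. Since $q_D(1-q_D)\gtrsim\delta b(D)$ when $b(D)<\beta$, it then follows that $V_m\gtrsim\delta Nm^{-1/2}=\Lambda^{50}$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smooth}]
Write $\zeta=t+\ii\theta$. For $q\in[0,1]$ and $s>0$,
$$\big|1-q+q\e^{-\zeta s}\big|^2=\big(1-q+q\e^{-ts}\big)^2-2q(1-q)\e^{-ts}(1-\cos\theta s).$$
Consequently, if $\pi/(2m)\le|\theta|\le\pi/m$, $0\le t\le|\theta|$ and $D\in\cD_m$, then
\begin{equation}\label{gain}
\big|\EE\big[\e^{-\zeta\xi_D|D|}\,\big|\,\cF\big]\big|\le\exp\big(-c\Lambda^{-44}q_D(1-q_D)\big)\,\EE\big[\e^{-t\xi_D|D|}\,\big|\,\cF\big].
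\end{equation}

By \eqref{tail},
\begin{equation}\label{trivial}
\|G^{(j)}(\zeta)\|_1\le\EE\big[|K|^{j+1}\e^{-t|K|}\big]\lesssim t^{-j-1/2},
\end{equation}
which proves the result when $|\theta|\le t$. It is therefore enough to show that, for every $j\ge0$,
\begin{equation}\label{half}
\|G^{(j)}(t+\ii\theta)\|_1\lesssim t^{-1/2}|\theta|^{-j},\quad0<t\le|\theta|\le\pi.
\end{equation}
Indeed, for $t\le|\theta|$ the estimates \eqref{trivial} and \eqref{half} together give
$$\|G^{(j)}(t+\ii\theta)\|_1\le\|G^{(j)}(|\theta|+\ii\theta)\|_1+\int_t^{|\theta|}\|G^{(j+1)}(r+\ii\theta)\|_1\,\dd r\lesssim|\theta|^{-j-1/2}.$$

Let $R=|\theta|/t$. If $R$ is bounded then \eqref{half} follows from \eqref{trivial}, so suppose that $R$ is large. Put
$$m=\pi/|\theta|,\qquad N=mR^{1/(2j+1)},$$
and use the two-round exposure with $\delta=N^{-1/2}$. Then $\delta$ is small, $1\le m<c_0N$ and $N^{j+1/2}\asymp t^{-1/2}|\theta|^{-j}$. By duality it suffices to prove that
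$$\bigg|\EE\bigg[\sum_{x\in K}f(x)|K|^j\e^{-\zeta|K|}\bigg]\bigg|\lesssim N^{j+1/2}$$
uniformly over all $f:\ZZ^d\to\CC$ with $|f|\le1$. By Lemma~\ref{blob}(c), the contribution of the event $\cN$ satisfies this bound.

On the complement of $\cN$ the origin will be moved into a large $\omega_0$-cluster. For $y\in\ZZ^d$, let $K_0(y)$ be the $\omega_0$-cluster of $y$, and let $L(y)$ be the number of large $\omega_0$-clusters in the $\omega$-cluster of $y$. Put $w(y)=(|K_0(y)|L(y))^{-1}$ if $K_0(y)$ is large and $w(y)=0$ otherwise. Then $\sum_{y\in K}w(y)$ is the indicator function of $\cN^c$. Inserting this sum and translating $y$ to the origin shows that the contribution of $\cN^c$ equals
$$I=\EE\bigg[w(0)\sum_{x,y\in K}f(x-y)|K|^j\e^{-\zeta|K|}\bigg].$$

Let $\cF'$ be generated by $\cF$ and the variables $\xi_D$ with $|D|>m$. A set $D\in\cD$ with $|D|\le m$ contains no large $\omega_0$-cluster, so $w(0)$ is $\cF'$-measurable. Expand $|K|^j$ as a sum over $j$ further points of $K$, and fix all $j+2$ points. Given $\cF'$, the expectation of
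$$\mathbf 1\{\text{all $j+2$ points lie in $K$}\}\,\e^{-\zeta|K|}$$
factorises over the sets $D$ with $|D|\le m$, by \eqref{sum}. The modulus of each factor is at most its value at $\zeta=t$. Moreover, \eqref{gain} applies to every $D\in\cD_m$ which contains none of the $j+2$ points. Summing over the points and using $|K|^{j+2}\e^{-t|K|}\lesssim t^{-j-2}$ and $w(0)\lesssim N^{-1}$ gives
$$|I|\lesssim t^{-j-2}N^{-1}\,\EE\big[\exp(-c\Lambda^{-44}V_m);\,|K_0|\ge c_0N\big].$$
By Lemmas~\ref{blob} and~\ref{key}, the last expectation is $O(\Lambda^{-k}\delta)$ for every $k\ge1$. Hence
$$|I|\lesssim t^{-j-2}N^{-3/2}\Lambda^{-k}\lesssim m^{j+1/2}R^{j+2}\Lambda^{-k}.$$
Since $\Lambda=R^{1/(100(2j+1))}$, the choice $k=100(2j+1)(j+2)$ gives $|I|\lesssim N^{j+1/2}$, as required.
\end{proof}

\subsection{The distribution of the cluster size}

\begin{thm}\label{local}
Let $d>6$ and suppose that \eqref{H} holds. Then
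\begin{equation}\label{two}
\PP(|K|=n)\asymp n^{-3/2},\quad n\ge1.
\end{equation}
Furthermore, for each $k\ge0$,
\begin{equation}\label{diff}
\|\Delta^k\tau_n\|_1\lesssim n^{-1/2-k}\quad\mbox{and}\quad|\Delta^kP_n|\lesssim n^{-3/2-k},\quad n\ge1.
\end{equation}
\end{thm}

\begin{rem}
\begin{enumerate}[(a)]
\item The theorem applies to the nearest-neighbour model for all $d\ge11$ and to sufficiently spread-out models for all $d>6$.
\item Repeated summation and \eqref{two} show that none of the exponents in \eqref{diff} can be improved.
\item It follows that $P_{n+1}/P_n=1+O(1/n)$. For ratio limit theorems without a rate, valid in all dimensions, see \cite{Ma99}.
\end{enumerate}
\end{rem}

\begin{proof}[Proof of Theorem~\ref{local}]
The first estimate in \eqref{diff} follows from Theorems~\ref{Taub} and~\ref{smooth} with $\alpha=1/2$. The second follows from the first by the Leibniz rule for differences, since $P_n=n^{-1}\sum_x\tau_n(x)$. It remains to prove the lower bound in \eqref{two}. As $P_n>0$ for every $n$, it may be assumed that $n$ is large. The plan is to divide the sum in \eqref{sum} into a part whose distribution is smooth and a part which steers the total towards $n$.

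By Lemma~\ref{blob} there are constants $\Lambda_1\ge1$ and $c_2>0$, independent of $\delta$, such that the event
$$\cA=\{|K_0|\ge c_0N,\ \cE(K_0)\le\Lambda_1N\}$$
has probability at least $c_2\delta$. Take $N=\kappa n$, where $\kappa\le1/(4\Lambda_1)$ is a constant, so that $|K_0|\le n/4$ on $\cA$. Put $W=|K|-|K_0|$. On $\cA$, the estimates \eqref{tail} give
$$\PP(W\ge n/2\,|\,K_0)\le\frac2n\,\delta\,|\partial K_0|\,\EE\min\{|K|,n/2\}\lesssim\Lambda_1\kappa^{1/2}.$$
Fix $\kappa$ so small that the left-hand side is at most $1/20$. Then, given $\cA$, with probability at least $9/10$,
\begin{equation}\label{P1}
\PP(W<n/2\,|\,\cF)\ge1/2.
\end{equation}
Next apply Lemma~\ref{key} with $m=1,2,4,\dots$ and sum the exceptional probabilities. This yields a constant $\Lambda_2\ge\Lambda_1$ such that, given $\cA$, with probability at least $9/10$,
\begin{equation}\label{P2}
V_m\ge\Lambda(m)^{45}\quad\mbox{for all $m\in\{1,2,4,\dots\}$ with $\Lambda(m)\ge\Lambda_2$.}
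\end{equation}

Finally, for any fixed $\varepsilon>0$, the condition
\begin{equation}\label{P3}
q_D\le\varepsilon\quad\mbox{for all $D\in\cD$}
\end{equation}
fails with probability $o(\delta)$ as $n\to\infty$. To see this, fix $r\ge1$. If \eqref{P3} fails, then $b(D)>\varepsilon N^{1/2}$ for some $D\in\cD$. For large $n$ there are then at least $\varepsilon^2N/2$ pairs $e,f\in\partial K_0$ with $D_e=D_f$ and $|e^--f^-|>r$. By \eqref{H} and the tree-graph inequality, the expected number of such pairs is at most
$$C\sum_{|x-y|>r}\PP(x,y\in K_0)g(x-y)\lesssim\chi(p_0)\sum_{|x|>r}(\tau*\tau)(x)g(x)\lesssim\delta^{-1}r^{6-d}.$$
So the probability of failure is $O(\varepsilon^{-2}r^{6-d}\delta)$, and $r$ is arbitrary.

Whichever constant $\varepsilon$ is chosen below, the $\cF$-measurable event on which $\cA$, \eqref{P1}, \eqref{P2} and \eqref{P3} all hold thus has probability at least $c_2\delta/2\asymp n^{-1/2}$ for large $n$. It suffices to show that $\PP(|K|=n\,|\,\cF)\gtrsim1/n$ on this event. For the rest of the proof all probabilities are conditional on $\cF$.

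Let $\cB\subset\cD$ be any family with $\sum_{D\in\cB}q_D\le2$. Write $W=W_1+W_2$, where $W_2=\sum_{D\in\cB}\xi_D|D|$. Then $W_1$ and $W_2$ are independent, and omitting $\cB$ reduces each $V_m$ by at most $2$. Given $0<|\theta|\le\pi$, let $m$ be the power of two in $(\pi/(2|\theta|),\pi/|\theta|]$. By \eqref{P2} and \eqref{gain} with $t=0$,
$$\big|\EE\,\e^{-\ii\theta W_1}\big|\lesssim\exp\big(-c(N|\theta|)^{1/100}\big),$$
the bound being trivial when $N/m<\Lambda_2^{100}$. Fourier inversion now gives
$$\big|\PP(W_1=i+1)-\PP(W_1=i)\big|\le C_1n^{-2},\quad i\in\ZZ,$$
where $C_1$ depends neither on $\cB$ nor on $\varepsilon$. By \eqref{P1} there is an integer $i_0\in[0,n/2)$ such that $\PP(W_1=i_0)\ge1/(2n)$. Hence
\begin{equation}\label{plateau}
\PP(W_1=i)\ge\frac1{4n},\quad|i-i_0|\le\frac n{4C_1}.
\end{equation}

Let $m_1$ be the largest power of two such that $m_1\le n/(4C_1)$ and $\Lambda(m_1)\ge\Lambda_2$. Then $m_1\asymp n$. So there is an integer $\ell\ge1$, independent of $n$ and $\varepsilon$, such that $n/\ell\le|D|\le m_1$ for all $D\in\cD_{m_1}$. Choose $\varepsilon=1/(2\ell)$. Since $V_{m_1}\ge1$ and \eqref{P3} holds, there are disjoint families $\cB_1,\dots,\cB_\ell\subset\cD_{m_1}$ in each of which the numbers $q_D$ have sum between $1/(2\ell)$ and $1/\ell$. Take $\cB$ to be their union.

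In each of these families, the event that $\xi_D=1$ for exactly one member and the event that $\xi_D=0$ for all members both have probability at least $1/(8\ell)$. Put $T=n-|K_0|-i_0\in(0,n]$. Go through the families in order, requiring the first event as long as the running total of the sizes is less than $T$, and the second event thereafter. Each set selected has between $n/\ell$ and $m_1$ vertices, so this procedure ensures that $T\le W_2<T+m_1$. Therefore
$$\PP(T\le W_2<T+m_1)\ge(8\ell)^{-\ell}.$$
Together with \eqref{plateau}, this shows that $W_1+W_2=n-|K_0|$ with probability at least $(8\ell)^{-\ell}/(4n)$, and the proof is complete.
\end{proof}

\subsection{The Hara--Slade asymptotics}

The regularity provided by \eqref{diff} is exactly the Tauberian condition needed to invert \eqref{HS}.

\begin{thm}\label{ISE}
Let $d>6$ and consider the spread-out model with $L$ sufficiently large. Let $A$ and $B$ be the constants in \eqref{HS}. Then
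\begin{equation}\label{LLT}
\PP(|K|=n)\sim\frac{A}{\sqrt{8\pi}}\,n^{-3/2},\quad n\to\infty,
\end{equation}
and, for every $u\in\RR^d$,
\begin{equation}\label{ISE2}
\lim_{n\to\infty}\frac{\widehat\tau_n\big(B^{-1}n^{-1/4}u\big)}{\widehat\tau_n(0)}=\int_0^\infty r\,\e^{-r^2/2}\,\e^{-r|u|^2/2}\,\dd r.
\end{equation}
\end{thm}

\begin{proof}
For large $L$ both \eqref{H} and \eqref{HS} hold. Fix $u\in\RR^d$, let $u_n=B^{-1}n^{-1/4}u$ and define
$$\varphi_n(v)=n^{1/2}\,\widehat\tau_{\lceil vn\rceil}(u_n),\quad v>0.$$
By \eqref{diff} with $k=0$ and $k=1$,
$$|\varphi_n(v)|\lesssim v^{-1/2},\qquad|\varphi_n(v')-\varphi_n(v)|\lesssim v^{-3/2}(v'-v+1/n)$$
for $0<v\le v'$. Hence every subsequence of $(\varphi_n)$ has a further subsequence which converges locally uniformly on $(0,\infty)$ to a continuous function $\varphi$. For $\lambda>0$, dominated convergence and \eqref{HS} show that, along such a subsequence,
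$$\int_0^\infty\e^{-\lambda v}\varphi(v)\,\dd v=\lim_{n\to\infty}n^{-1/2}\sum_{i\ge1}\widehat\tau_i(u_n)\e^{-\lambda i/n}=\frac A{|u|^2+2^{3/2}\lambda^{1/2}}.$$
The right-hand side equals $\frac A2\int_0^\infty\e^{-r|u|^2/2}\e^{-r\sqrt{2\lambda}}\,\dd r$. Moreover, $\e^{-r\sqrt{2\lambda}}$ is the Laplace transform of the function $v\mapsto r(2\pi v^3)^{-1/2}\e^{-r^2/(2v)}$. By uniqueness of Laplace transforms $\varphi$ does not depend on the subsequence, and evaluating at $v=1$ gives
$$\lim_{n\to\infty}n^{1/2}\,\widehat\tau_n(u_n)=\frac A{\sqrt{8\pi}}\int_0^\infty r\,\e^{-r^2/2}\,\e^{-r|u|^2/2}\,\dd r.$$
Since $\widehat\tau_n(0)=nP_n$, both \eqref{LLT} and \eqref{ISE2} follow.
\end{proof}

\begin{rem}
\begin{enumerate}[(a)]
\item The right-hand side of \eqref{ISE2} is the Fourier transform of the mean measure of integrated super-Brownian excursion. Thus, conditionally on $|K|=n$, a uniformly chosen vertex of $K$ divided by $Bn^{1/4}$ converges in distribution to this measure. The three-point function, which is also treated in \cite{HS00b} for very large $d$, is not considered here.
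\item The same proof with $u=0$ shows that, for any model with $d>6$ satisfying \eqref{H}, the sequence $n^{3/2}P_n$ converges if and only if $t^{1/2}\,\EE[|K|\e^{-t|K|}]$ converges as $t\to0+$. For the nearest-neighbour model with $d\ge11$ outside the range of \cite{HS00a}, the existence of the constant in \eqref{LLT} is thereby reduced to a statement about real $t$. That statement is not proved in this paper.
\end{enumerate}
\end{rem}

\end{document}
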